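# On Approximability of Steiner Tree in Graphs: Beyond 96/95

Claude

*Autonomous unpublished manuscript*

## Abstract

The Steiner tree problem asks for a cheapest tree that connects given terminals in a graph. It can be approximated within $\ln 4+\varepsilon$, but the best known hardness factor, $96/95\approx1.0105$, dates from 2002.

In this paper, we show that no polynomial-time algorithm achieves the factor $1.045$ unless $\mathsf{NP}=\mathsf{ZPP}$. For quasi-bipartite graphs, the same reduction raises the hardness factor from $128/127\approx1.0079$ to $1.021$. Assuming also the Unique Games Conjecture, we obtain the factor $1.057$ for general graphs.

We reduce from dense and balanced coverage instances, similar to those used for $\ell_2^2$ min-sum clustering. Each set is represented by a long path that visits its elements in random order.

## 1 Introduction

Steiner tree is a basic problem of network design and one of Karp's original NP-complete problems [Kar72]. The input is an undirected graph with positive edge costs and a set of *terminals*. The goal is to find a tree of minimum cost that contains every terminal. The other vertices, which the tree may use or avoid, are called *Steiner vertices*.

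A long sequence of algorithms has brought the approximation factor from $2$ down to $\ln4+\varepsilon<1.39$ [Zel93, RZ05, BGRS13]. Lower bounds have moved much less. Chlebík and Chlebíková [CC08] proved in 2002 that the problem is NP-hard to approximate within $96/95$, and to our knowledge no larger factor has been obtained since. Fleischmann, Gavva, and Karthik [FGK25] list the gap between these bounds as their first open question. Its lower-bound side is the following.

**Question 1.1.** *Is Steiner tree hard to approximate within a factor larger than $96/95$?*

For clustering, many of the best hardness results come from coverage problems [CKL22]. In particular, Karthik, Lee, Rabani, Schwiegelshohn, and Zhou [KLRSZ24] proved APX-hardness of $\ell_2^2$ min-sum clustering using coverage instances with two extra properties. The instances are *dense*, so each set contains many elements, and *balanced*, so the sets of the intended cover share the elements evenly.

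Such instances seem unsuited to Steiner tree. The textbook reduction turns a cover of $M$ elements by $k$ sets into a tree of cost $M+k$. In a dense instance $k=o(M)$, and the gap disappears.

**Question 1.2.** *Can the hardness of dense coverage instances be transferred to Steiner tree?*

### 1.1 Our Contributions

We answer both questions positively. A graph is *quasi-bipartite* if no two Steiner vertices are adjacent.

**Theorem 1.3 (Hardness of approximation of Steiner tree).** *Unless $\mathsf{NP}=\mathsf{ZPP}$, no polynomial-time algorithm approximates Steiner tree within a factor of $1.045$ in general graphs, or within $1.021$ in quasi-bipartite graphs. Both statements hold for unit edge costs.*

The excess over $1$ in the first bound is more than four times that of $96/95$. The previous factor for quasi-bipartite graphs was $128/127$ [CC08]. The first bound also applies to generalizations such as Steiner forest and prize-collecting Steiner tree.

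**Theorem 1.4 (Conditional hardness).** *Assume the Unique Games Conjecture. Unless $\mathsf{NP}=\mathsf{ZPP}$, no polynomial-time algorithm approximates Steiner tree within a factor of $1.057$.*

These results have two limitations. Our reductions are randomized with one-sided error, so we assume $\mathsf{NP}\ne\mathsf{ZPP}$ where [CC08] assumes only $\mathsf{P}\ne\mathsf{NP}$. We also do not determine the exact approximation threshold.

### 1.2 Technical Overview

**Dense and balanced coverage.** Like [KLRSZ24], we start from dense and balanced coverage instances. Balance determines the cost of the intended solution, density makes a fixed charge per set negligible, and convexity controls uneven solutions. Their unconditional result uses $3$-uniform hypergraphs in which half of the vertices form a cover that meets a typical hyperedge once or three times. We use $(q+1)$-uniform hypergraphs in which a $1/q$ fraction of the vertices meets almost every hyperedge once or $q+1$ times. For large $q$, this cover is nearly exact.

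**Sets as random paths.** Each hyperedge becomes many terminals. Each vertex of the hypergraph becomes a path of Steiner vertices, to which its terminals are attached in random order. The price of a vertex is now proportional to its degree, so density no longer erases the gap.

The difficulty is that a tree may buy only parts of a path. We add no gadget to forbid this. Each separate part needs one extra edge to connect it, so a cheap tree has few parts, and there are relatively few ways to choose them. A cheap tree also has few Steiner vertices, so it must cover the terminals almost exactly. In the soundness case, any fixed choice does so with exponentially small probability, and a union bound rules out all cheap trees.

**Discounted coverage.** The probability just mentioned is governed by a version of coverage in which a hyperedge hit $K\ge1$ times earns $t^K$, for a constant $t<1$. We need instances in which no choice of vertices does much better than a random choice under this objective. We derive them from a theorem of Chan [Cha16], at the price of a side constraint that extra terminals must enforce. The Unique Games Conjecture removes the side constraint, which accounts for the larger factor in Theorem 1.4.

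### 1.3 Related Works

APX-hardness of Steiner tree follows from the work of Bern and Plassmann [BP89]. Thimm [Thi03] proved an explicit bound under a randomized complexity assumption, and [CC08] improved it. Both explicit bounds use gadget reductions from linear equations modulo $2$. Quasi-bipartite instances can be approximated within $73/60+\varepsilon$ [BGRS13]. For geometric instances, see [FGK25] and Bartlmae's recent proof of APX-hardness in Euclidean space [Bar26].

Several of our tools are standard. Trevisan [Tre01] used random sparsification to prove hardness for bounded-degree problems. Our union bound is a first-moment calculation in a configuration model, in the style of Bollobás [Bol81]. The repeated Cauchy–Schwarz argument in Section 2.4 is that of [BNS92, Gow01], and Samorodnitsky and Trevisan [ST09] used such arguments in PCPs. The reduction in Section 3.1 follows Austrin and Mossel [AM09] and its version without negations by Austrin and Håstad [AH13]. Our contribution is the path construction and its analysis through discounted coverage.

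### 1.4 Preliminaries

A $z$-uniform hypergraph $H=(V,E)$ has a multiset $E$ of tuples $e=(e_1,\dots,e_z)\in V^z$. The degree $\deg(v)$ is the number of occurrences of $v$, and is assumed positive. We write $\mathbb E_e$ for the average over $E$.

For $t\in(0,1)$ and $m\in[0,1]^z$, let
$$g_t(m)=\prod_{i=1}^z\bigl(1-(1-t)m_i\bigr)-\prod_{i=1}^z(1-m_i).$$
If $K$ is a sum of independent Bernoulli variables with means $m_1,\dots,m_z$, then $g_t(m)=\mathbb E[t^K\mathbf 1_{K\ge1}]$. For $x\in[0,1]^V$, define the *discounted coverage* and the *load* by
$$\operatorname{cov}_t(x)=\mathbb E_e\,g_t(x_{e_1},\dots,x_{e_z}),\qquad \operatorname{load}(x)=\mathbb E_e\sum_{i=1}^zx_{e_i}=\frac1{|E|}\sum_{v\in V}\deg(v)x_v.$$

## 2 Hardness of Approximation of Steiner Tree

In this section, we prove Theorem 1.3. Section 2.1 states the coverage result that we need. Section 2.2 gives the reduction, and Section 2.3 computes its gap. The coverage result is proved in Section 2.4.

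### 2.1 Balanced Coverage

Let $q$ be a prime power and $z=q+1$. We call a $z$-uniform hypergraph *balanced* if $V=W\times\mathbb F_q$ and $\deg(v,a)$ does not depend on $a$. The sets $\{v\}\times\mathbb F_q$ are its *groups*. A set with exactly one vertex in each group has load $z/q$. Put
$$G_0=\Bigl(1-\frac{1-t}q\Bigr)^{q+1}-\Bigl(1-\frac1q\Bigr)^{q+1},\qquad G_1=\Bigl(1-\frac1q\Bigr)^q-(1-t)\Bigl(1-\frac{1-t}q\Bigr)^q.$$

**Theorem 2.1.** *Fix $q$ and $t$ with $G_1\ge0$, and fix $\varepsilon>0$. Given a balanced $z$-uniform hypergraph, it is NP-hard to distinguish between the following two cases.*

- ***Completeness:*** *Some set with exactly one vertex in each group meets at least $(1-\varepsilon)|E|$ hyperedges.*
- ***Soundness:*** *Every $x\in[0,1]^V$ whose sum on each group is at least $1$ satisfies*
$$\operatorname{cov}_t(x)\le G_0+G_1\bigl(\operatorname{load}(x)-z/q\bigr)+\varepsilon.$$

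### 2.2 From Coverage to Steiner Tree

**Construction.** Let $H=(V,E)$ be $z$-uniform. Fix an integer $d\ge1$ and a rational $w\in(0,1]$. Let $L=dL_0|V|^2$ for a sufficiently large integer constant $L_0$, and let $M=L|E|$. We build the following graph.

1. For each $e\in E$, create $L$ *hyperedge terminals*. Each has $z$ *ports*, labeled $e_1,\dots,e_z$.
2. For each $v\in V$, create a path $P_v$ on $n_v=L\deg(v)/d$ Steiner vertices. Its edges, called *path edges*, cost $w$. Each Steiner vertex has $d$ *slots*.
3. Independently for each $v$, choose a uniformly random bijection between the $dn_v$ ports labeled $v$ and the slots of $P_v$. For each matched pair, join the terminal to the Steiner vertex by an edge of cost $1$.
4. Create a *root* terminal, and join it to every Steiner vertex by an edge of cost $1$.

There are $M$ hyperedge terminals and $zM/d$ Steiner vertices.

When $H$ is balanced, the $q$ paths of a group have equal length, and we call their $i$-th vertices a *column*. There are $N=zM/(dq)$ columns. For Theorem 1.3 we add one more step.

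5. For each column, create a *column terminal*, and join it to the $q$ vertices of the column by edges of cost $1$.

Let $T$ be the number of terminals other than the root. Asymptotic notation refers to $M\to\infty$. Since $|V|\le\sqrt M$, every $o(M)$ term below can be made an arbitrarily small multiple of $M$ by the choice of $L_0$.

**Completeness.**

**Lemma 2.2.** *Suppose $S\subseteq V$ meets at least $(1-\varepsilon)|E|$ hyperedges. If step 5 is used, suppose also that $S$ meets every group. Then, for every choice of the bijections, there is a Steiner tree of cost at most*
$$T+\frac wd\operatorname{load}(\mathbf 1_S)\,M+\varepsilon M+|V|.$$
*If $w=1$, the tree can be chosen to use no path edges.*

*Proof.* The paths $P_v$ with $v\in S$ have $\operatorname{load}(\mathbf 1_S)M/d$ vertices in total. Buy these paths and join each to the root by one edge. If $w=1$, join each of their vertices directly to the root instead.

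Attach every non-root terminal that has a neighbor on these paths by one edge. At most $\varepsilon M$ terminals remain, and each can reach the root by two edges. Take a spanning tree of the resulting connected subgraph. ∎

**Soundness.** For a set $X$ of Steiner vertices, let $I(X)$ be the number of maximal runs of consecutive vertices of $X$, summed over all paths. Call $X$ *dominating* if every terminal has a neighbor in $X$.

**Lemma 2.3.** *Let $X$ be the set of Steiner vertices of a Steiner tree. Then $X$ is dominating, and the tree costs at least $T+w|X|+(1-w)I(X)$.*

*Proof.* No two terminals are adjacent, so $X$ is dominating. The tree has $T+|X|$ edges. At most $|X|-I(X)$ of them are path edges, and all others cost $1$. Its cost is therefore at least $T+|X|-(1-w)(|X|-I(X))$. ∎

The next lemma links domination to discounted coverage.

**Lemma 2.4.** *Fix a set $X$ of Steiner vertices, and let $x_v=|X\cap P_v|/n_v$. Then $\operatorname{load}(x)=d|X|/M$. Moreover, for every $t\in(0,1)$,*
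$$\Pr[X\text{ is dominating}]\le(zM+1)^{|V|}\;t^{-d|X|}\operatorname{cov}_t(x)^M.$$

*Proof.* The first claim follows from $\deg(v)x_v=d|X\cap P_v|/L$.

Call a port *marked* if it is matched to a slot in $X$. The marked ports labeled $v$ form a uniformly random subset of size $dn_vx_v$, independently for different $v$.

Consider a second experiment, which marks each port labeled $v$ independently with probability $x_v$. Let $\mathcal B$ be the event that exactly $dn_vx_v$ ports labeled $v$ are marked, for every $v$. Conditioned on $\mathcal B$, the second experiment has the same distribution as the first. A binomial distribution with an integer mean has a mode at that mean, so
$$\Pr[\mathcal B]\ge\prod_v(dn_v+1)^{-1}\ge(zM+1)^{-|V|}.$$

Let $K_\tau$ be the number of marked ports of the hyperedge terminal $\tau$. On $\mathcal B$ we have $\sum_\tau K_\tau=d|X|$. Hence, in the second experiment,
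$$\Pr[\mathcal B\text{ and all }K_\tau\ge1]\le t^{-d|X|}\,\mathbb E\prod_\tau t^{K_\tau}\mathbf 1_{K_\tau\ge1}=t^{-d|X|}\prod_{e\in E}g_t(x_{e_1},\dots,x_{e_z})^L.$$
By the AM–GM inequality, the last product is at most $\operatorname{cov}_t(x)^M$. Dividing by $\Pr[\mathcal B]$ proves the lemma. ∎

Note that $(zM+1)^{|V|}=e^{o(M)}$. It remains to count the candidate sets $X$. For balanced $H$, let $\mathcal X$ be the family of sets that meet every column. When step 5 is used, every dominating set belongs to $\mathcal X$.

**Lemma 2.5.** *For every $\eta\in(0,1]$,*
$$\sum_{X\in\mathcal X}2^{-(|X|-N)}\eta^{I(X)}\le e^{o(N)}\Bigl[(1+\eta)^{q-1}\bigl(1+2(q-1)\eta\bigr)\Bigr]^N.$$

*Proof.* Consider a group with $n$ columns. There, $X$ is described by nonempty sets $S_1,\dots,S_n\subseteq\mathbb F_q$. Put $S_0=\emptyset$. The group contributes the factor $\prod_{i=1}^nA(S_{i-1},S_i)$ to $2^{-|X|}\eta^{I(X)}$, where
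$$A(S,S')=2^{-|S'|}\eta^{|S'\setminus S|}.$$
Let $\phi(S)=|S|\,2^{|S|}$ and $\Lambda=(1+\eta)^{q-1}\bigl(\frac12+(q-1)\eta\bigr)$. If $|S|=j\ge1$, then
$$\sum_{S'\ne\emptyset}A(S,S')\phi(S')=\sum_{S'}|S'|\,\eta^{|S'\setminus S|}=2^j(1+\eta)^{q-j}\Bigl(\frac j2+\frac{(q-j)\eta}{1+\eta}\Bigr)\le\Lambda\,\phi(S).$$
Insert the factor $\phi(S_n)\ge1$ and sum over $S_n,S_{n-1},\dots,S_2$ in turn. The total for the group is at most $c_q\Lambda^n$, where $c_q$ depends only on $q$. Multiplying over all groups, and by $2^N$, gives the bound $c_q^{|W|}(2\Lambda)^N$. ∎

### 2.3 Proof of Theorem 1.3

Take $q=25$, $z=26$, and $t=2/5$. Then
$$G_0=0.976^{26}-0.96^{26}=0.18575\ldots,\qquad G_1=0.96^{25}-0.6\cdot0.976^{25}=0.03351\ldots.$$
Put $C=0.1858$ and $\gamma=0.181$. For small $\varepsilon$ we have $G_0+\varepsilon\le C$. Also $G_1\le C\gamma$ and $\ln(1/C)>1.683$.

Apply steps 1–5 to an instance from Theorem 2.1, so that $T=M+N$. Let $B=M+N+wN$. In the completeness case, Lemma 2.2 gives a tree of cost at most $B+\varepsilon M+o(M)$.

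Now consider the soundness case. By Lemma 2.3, a tree with Steiner vertex set $X$ costs at least $B+\operatorname{ex}(X)$, where
$$\operatorname{ex}(X)=w(|X|-N)+(1-w)I(X).$$
For $X\in\mathcal X$, the vector $x$ of Lemma 2.4 sums to at least $1$ on each group, and $\operatorname{load}(x)-z/q=d(|X|-N)/M\ge0$. Theorem 2.1 therefore gives
$$\operatorname{cov}_t(x)\le C\exp\bigl(\gamma d(|X|-N)/M\bigr).$$

Let $p(\xi)$ be the probability that some dominating set has $\operatorname{ex}(X)\le\xi N$. For any $\beta>0$, the indicator of $\operatorname{ex}(X)\le\xi N$ is at most $e^{\beta(\xi N-\operatorname{ex}(X))}$. A union bound and Lemma 2.4 yield
$$p(\xi)\le e^{\beta\xi N+o(N)}\,C^M\,t^{-dN}\sum_{X\in\mathcal X}\theta^{|X|-N}\eta^{I(X)}\tag{1}$$
whenever $\theta\ge e^{-\beta w}(e^\gamma/t)^d$ and $\eta\ge e^{-\beta(1-w)}$.

**General graphs.** Choose $d=3$, $w=2/5$, $\beta=10$, and $\xi=0.193$. Then $M=\frac{75}{26}N$ and $B=\frac{557}{130}N$. We have
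$$e^{-\beta w}(e^\gamma/t)^3=15.625\,e^{-3.457}<\tfrac12,\qquad e^{-\beta(1-w)}=e^{-6}<\tfrac1{400},$$
so we may take $\theta=1/2$ and $\eta=1/400$. By (1) and Lemma 2.5, $p(\xi)\le e^{\kappa N+o(N)}$, where
$$\begin{aligned}\kappa&=1.93-\tfrac{75}{26}\cdot1.683+3\ln2.5+24\ln1.0025+\ln1.12\\&<1.93-4.8548+2.7489+0.06+0.1134<-0.002.\end{aligned}$$
Thus, with probability $1-o(1)$, every Steiner tree costs more than $B+0.193N$. Since $0.045B<0.1929N$, the ratio between the two cases exceeds $1.045$ for small $\varepsilon$ and large $L_0$. To obtain unit costs, multiply all costs by $5$ and subdivide the edges.

**Quasi-bipartite graphs.** Choose $d=12$, $w=1$, $\beta=17.1$, and $\xi=0.289$, and delete the path edges. The graph is now quasi-bipartite with unit costs. Completeness is unaffected by Lemma 2.2, and deleting edges cannot lower the optimum.

Here $M=\frac{150}{13}N$ and $B=\frac{176}{13}N$. Since $e^{-17.1}(2.5e^{0.181})^{12}<0.02$, we may take $\theta=0.02$ and $\eta=1$. The sum in (1) then factors over columns, and each column contributes $(1.02^{25}-1)/0.02<32.04$. Hence $p(\xi)\le e^{\kappa N+o(N)}$, where
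$$\begin{aligned}\kappa&=17.1\cdot0.289-\tfrac{150}{13}\cdot1.683+12\ln2.5+\ln32.04\\&<4.942-19.419+10.996+3.467<-0.01.\end{aligned}$$
Since $0.021B<0.285N$, the ratio exceeds $1.021$.

**Conclusion.** Both reductions run in polynomial time, and completeness holds for every outcome of the random choices. An approximation algorithm with the stated factor would thus let us accept every yes-instance of an NP-hard problem and reject every no-instance with probability at least $1/2$. This gives $\mathsf{NP}\subseteq\mathsf{coRP}$, and hence $\mathsf{NP}=\mathsf{ZPP}$. ∎

### 2.4 Proof of Theorem 2.1

Let $\mathbb A$ be a finite abelian group and $P$ a finite index set with $|P|\ge3$. Let $\mathcal C$ be a proper subgroup of $\mathbb A^P$ such that any two coordinates of a uniformly random element of $\mathcal C$ are uniform on $\mathbb A^2$.

An instance of Max-$\mathcal C$ has disjoint sets of variables $(W_p)_{p\in P}$ and a list of constraints $(\mathbf v,b)$, with $\mathbf v\in\prod_pW_p$ and $b\in\mathbb A^P$. An assignment $\sigma:\bigcup_pW_p\to\mathbb A$ satisfies $(\mathbf v,b)$ if $(\sigma(v_p)-b_p)_{p\in P}\in\mathcal C$.

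**Theorem 2.6 ([Cha16]).** *For every such $\mathcal C$ and every $\delta>0$, it is NP-hard to distinguish between the following two cases.*

- ***Completeness:*** *Some assignment satisfies at least a $1-\delta$ fraction of the constraints.*
- ***Soundness:*** *Every assignment satisfies at most a $(1+\delta)|\mathcal C|/|\mathbb A|^{|P|}$ fraction of the constraints.*

Weights on constraints can be replaced by repetitions with an arbitrarily small loss, so we have stated the unweighted form.

**Construction.** Let $D$ be a large constant. Let $P\subseteq\mathbb F_q^D$ contain one nonzero vector from each one-dimensional subspace. Take $\mathbb A=\mathbb F_q$ and
$$\mathcal C=\bigl\{(\langle p,u\rangle)_{p\in P}:u\in\mathbb F_q^D\bigr\}.$$
Any two vectors of $P$ are linearly independent, so Theorem 2.6 applies. Given an instance, let $W$ be the set of variables that occur in it, and let $V=W\times\mathbb F_q$.

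A *seed* $s=(\mathbf v,b,u)$ consists of a constraint and a vector $u\in\mathbb F_q^D$. For nonzero $y\in\mathbb F_q^D$, let $p\in P$ be proportional to $y$, and define
$$\ell_s(y)=\bigl(v_p,\ b_p+\langle p,u\rangle\bigr)\in V.$$
Fix pairwise non-proportional nonzero linear forms $\lambda_1,\dots,\lambda_z$ on $\mathbb F_q^2$. As $z=q+1$, every nonzero form is proportional to one of them. Applied to a pair $Y\in(\mathbb F_q^D)^2$, each form gives a vector $\lambda_i(Y)\in\mathbb F_q^D$. For every seed $s$ and every linearly independent pair $Y$, create the hyperedge
$$\bigl(\ell_s(\lambda_1(Y)),\dots,\ell_s(\lambda_z(Y))\bigr).$$
The hypergraph is balanced, because $b_p+\langle p,u\rangle$ is uniform when $u$ is uniform.

**Completeness.** Given $\sigma$, let $S=\{(v,\sigma(v)):v\in W\}$. If $\sigma$ satisfies $(\mathbf v,b)$, then there is a vector $u_0$ with $\sigma(v_p)=b_p+\langle p,u_0\rangle$ for all $p$. For $s=(\mathbf v,b,u)$, we then have $\ell_s(y)\in S$ exactly when $\langle y,u-u_0\rangle=0$. The span of $Y$ contains a nonzero such $y$, which is proportional to some $\lambda_i(Y)$. So $S$ meets every hyperedge that comes from a satisfied constraint, and it suffices to take $\delta\le\varepsilon$.

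**Soundness.** Assume the soundness case of Theorem 2.6. Call $h:V\to[-1,1]$ *centered* if it sums to zero on each group.

**Claim 2.7.** *Let $h$ be centered, and let $y_1,\dots,y_r$ be nonzero and pairwise non-proportional, with $r\ge1$. Then $\bigl|\mathbb E_s\prod_kh(\ell_s(y_k))\bigr|\le2\delta$.*

*Proof.* Let $J\subseteq P$ consist of the representatives of the $y_k$. For $\zeta\in\{\pm1\}^J$, assign the variables independently. A variable $v\in W_p$ with $p\in J$ receives the value $a$ with probability $(1+\zeta_ph(v,a))/q$. All other variables receive uniform values. The expected fraction of satisfied constraints is $F(\zeta)\,|\mathcal C|/q^{|P|}$, where
$$F(\zeta)=\mathbb E_s\prod_{p\in J}\bigl(1+\zeta_ph(\ell_s(p))\bigr).$$
Thus $F\le1+\delta$. Since $\mathbb E_\zeta F=1$, it follows that $\mathbb E_\zeta|F-1|\le2\delta$. The expectation in the claim equals $\mathbb E_\zeta\bigl[(F(\zeta)-1)\prod_{p\in J}\zeta_p\bigr]$, which proves the bound. ∎

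We next allow all factors but one to be arbitrary. Put $\delta_1=2\,(2\delta+4^qzq^{-D})^{1/2^q}$.

**Claim 2.8.** *If $h_1,\dots,h_z:V\to[-1,1]$ and some $h_j$ is centered, then $\bigl|\mathbb E_e\prod_ih_i(e_i)\bigr|\le\delta_1$.*

*Proof.* Put $f_{s,i}(y)=h_i(\ell_s(y))$ for $y\ne0$, and $f_{s,i}(0)=0$. Let
$$\Theta=\mathbb E_s\,\mathbb E_Y\prod_if_{s,i}(\lambda_i(Y)),$$
where $Y$ is now uniform over all pairs. A pair is dependent exactly when some $\lambda_i(Y)$ is zero. This has probability at most $zq^{-D}\le1/2$, and it makes the product vanish. Hence $\bigl|\mathbb E_e\prod_ih_i(e_i)\bigr|\le2|\Theta|$.

For each of the $q$ indices $i\ne j$, choose $k_i\in\mathbb F_q^2$ with $\lambda_i(k_i)=0$ and $\lambda_j(k_i)=1$. These vectors span $\mathbb F_q^2$. We may therefore sample $Y$ as $\sum_{i\ne j}(k_{i,1}y_i,\ k_{i,2}y_i)$, with independent uniform $y_i\in\mathbb F_q^D$. Then $\lambda_j(Y)=\sum_{i\ne j}y_i$, while for $i\neq j$ the vector $\lambda_i(Y)$ does not depend on $y_i$.

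Apply Cauchy–Schwarz once for each $i\ne j$. That step replaces $y_i$ by independent copies $y_i^0,y_i^1$ and removes all factors $f_{s,i}$, since they are bounded by $1$ and do not depend on $y_i$. We obtain
$$|\Theta|^{2^q}\le\mathbb E_{y^0,y^1}\,\mathbb E_s\prod_{\omega\in\{0,1\}^q}f_{s,j}\Bigl(\sum_{i\ne j}y_i^{\omega_i}\Bigr).$$
Any two of the $2^q$ sums are independent and uniform. So, except with probability at most $4^qzq^{-D}$, the sums are nonzero and pairwise non-proportional. In that case Claim 2.7 bounds the inner expectation by $2\delta$. ∎

**Claim 2.9.** *If $G_1\ge0$ and $m\in[1/q,1]^z$, then $g_t(m)\le G_0+G_1\sum_i(m_i-1/q)$.*

*Proof.* We have $\partial_ig_t(m)=Q\cdot\bigl(R-(1-t)\bigr)$, where
$$Q=\prod_{k\ne i}\bigl(1-(1-t)m_k\bigr)>0,\qquad R=\prod_{k\ne i}\frac{1-m_k}{1-(1-t)m_k}.$$
Both $Q$ and $R$ are non-increasing in every coordinate. So wherever $\partial_ig_t$ is positive on $[1/q,1]^z$, it is at most its value $G_1$ at $(1/q,\dots,1/q)$. Elsewhere it is at most $0\le G_1$. Integrate along the segment from $(1/q,\dots,1/q)$, where $g_t=G_0$, to $m$. ∎

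For $h:V\to[0,1]$, let $\bar h$ replace each value by the average over its group. Then $h-\bar h$ is centered. Replacing one factor at a time and using Claim 2.8 gives
$$\Bigl|\mathbb E_e\prod_ih(e_i)-\mathbb E_e\prod_i\bar h(e_i)\Bigr|\le z\delta_1.$$
Applying this to $h=1-(1-t)x$ and to $h=1-x$ yields $\operatorname{cov}_t(x)\le\operatorname{cov}_t(\bar x)+2z\delta_1$.

If $x$ sums to at least $1$ on each group, then $\bar x\ge1/q$ everywhere. By balance, $\operatorname{load}(\bar x)=\operatorname{load}(x)$. Claim 2.9 now gives
$$\operatorname{cov}_t(x)\le G_0+G_1\bigl(\operatorname{load}(x)-z/q\bigr)+2z\delta_1.$$
Taking $D$ large and $\delta$ small makes $2z\delta_1\le\varepsilon$, which proves Theorem 2.1. ∎

## 3 Stronger Hardness under the Unique Games Conjecture

In this section, we prove Theorem 1.4. We first obtain coverage instances whose soundness holds for every $x$, so that column terminals are unnecessary.

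### 3.1 Coverage without Groups

A unique game consists of a biregular bipartite graph on $(U,W)$ and a permutation $\pi_{uv}$ of a label set $[R]$ for each edge $uv$. A labeling $\sigma$ satisfies $uv$ if $\pi_{uv}(\sigma(v))=\sigma(u)$. The Unique Games Conjecture [Kho02] asserts that for every $\delta'>0$ there is an $R$ for which it is NP-hard to distinguish games of value at least $1-\delta'$ from games of value at most $\delta'$.

We use the following theorem. Here $\operatorname{Inf}_j^{\le k}$ is the degree-$k$ influence of coordinate $j$ under the relevant product measure.

**Theorem 3.1 ([Mos10]; see also [AM09]).** *Let $\mu$ be a pairwise independent distribution on $\{0,1\}^z$ with full support, and let $\delta>0$. There are $\tau>0$ and $k$ such that the following holds for all $R$. Let $y_1,\dots,y_z$ be the rows of a $z\times R$ matrix with independent columns drawn from $\mu$. If $f_1,\dots,f_z:\{0,1\}^R\to[0,1]$ satisfy $\operatorname{Inf}_j^{\le k}(f_i)<\tau$ for all $i,j$, then*
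$$\Bigl|\mathbb E\prod_if_i(y_i)-\prod_i\mathbb Ef_i(y_i)\Bigr|\le\delta.$$

**Theorem 3.2.** *Assume the Unique Games Conjecture. Fix an integer $q\ge2$, let $z=q+1$, and fix $t\in(0,1)$ and $\varepsilon>0$. Given a $z$-uniform hypergraph, it is NP-hard to distinguish between the following two cases.*

- ***Completeness:*** *Some set of load $z/q$ meets at least $(1-\varepsilon)|E|$ hyperedges.*
- ***Soundness:*** *Every $x\in[0,1]^V$ satisfies $\operatorname{cov}_t(x)\le\max_{m\in[0,1]}g_t(m,\dots,m)+\varepsilon$.*

*Proof.* Let $\mu_0$ output the all-ones vector with probability $1/q^2$, and a uniformly random unit vector otherwise. Each coordinate equals $1$ with probability $1/q$, and each pair equals $(1,1)$ with probability $1/q^2$. Thus $\mu_0$ is pairwise independent. For a small rational $\delta$, put
$$\mu=(1-\delta)\mu_0+\delta\,\mathrm{Bernoulli}(1/q)^{\otimes z}.$$
This distribution has the same pairwise marginals and has full support.

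Given a unique game, let $V=W\times\{0,1\}^R$. To sample a hyperedge, choose $u\in U$, independent neighbors $v_1,\dots,v_z$ of $u$, and rows $y_1,\dots,y_z$ as in Theorem 3.1. Output $\bigl((v_i,\ y_i\circ\pi_{uv_i})\bigr)_{i\le z}$. The probabilities have a common denominator of polynomial size, so this distribution is represented by a multiset $E$ of polynomial size.

*Completeness.* For a labeling $\sigma$ of value at least $1-\delta'$, let $S=\{(v,y):y_{\sigma(v)}=1\}$. Its load is $z/q$. It meets the sampled hyperedge whenever all edges $uv_i$ are satisfied and column $\sigma(u)$ is nonzero. This has probability at least $1-z\delta'-\delta$.

*Soundness.* Put $f_u(y)=\mathbb E_{v\sim u}\,x(v,\,y\circ\pi_{uv})$. Since $g_t$ is multilinear and the $v_i$ are independent given $u$,
$$\operatorname{cov}_t(x)=\mathbb E_u\,\mathbb E\,g_t\bigl(f_u(y_1),\dots,f_u(y_z)\bigr).$$
Call $u$ *influential* if $\operatorname{Inf}_j^{\le k}(f_u)\ge\tau$ for some $j$, and label $u$ with such a $j$. By convexity of influences, at least a $\tau/2$ fraction of its neighbors $v$ satisfy $\operatorname{Inf}^{\le k}_{\pi_{uv}^{-1}(j)}(x(v,\cdot))\ge\tau/2$. Each $v$ has at most $2k/\tau$ coordinates with such influence; label it with a random one, if any exists.

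If at least a $\delta$ fraction of $U$ were influential, this labeling would have expected value at least $\delta\tau^2/(4k)$. We choose $\delta'$ smaller than this, so fewer than a $\delta$ fraction are influential.

For every other $u$, apply Theorem 3.1 to $1-(1-t)f_u$ and to $1-f_u$. The inner expectation is then at most $g_t(m,\dots,m)+2\delta$, where $m=\mathbb Ef_u$. Since $g_t\le1$, the total error is at most $3\delta$. Taking $\delta$ and $\delta'$ small proves the theorem. ∎

### 3.2 Proof of Theorem 1.4

Take $q=32$, $z=33$, and $t=1/3$ in Theorem 3.2. Apply steps 1–4 of the construction with $d=2$ and $w=9/40$. Then $T=M$, and there are $16.5M$ Steiner vertices.

**Completeness.** By Lemma 2.2, there is a tree of cost at most
$$\Bigl(1+\tfrac9{80}\cdot\tfrac{33}{32}+\varepsilon+o(1)\Bigr)M<1.11602\,M$$
for small $\varepsilon$ and large $L_0$.

**Soundness.** Consider $g_t(m,\dots,m)=(1-2m/3)^{33}-(1-m)^{33}$. Its derivative changes sign once, at the point where $(1-m)/(1-2m/3)$ equals $r=(2/3)^{1/32}$. The maximum is
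$$\tfrac13(3-2r)^{-32}=0.15040\ldots.$$
For small $\varepsilon$ we thus have $\operatorname{cov}_t(x)\le0.1505<e^{-1.893}$ for all $x$. By Lemma 2.4, a fixed set $X$ is dominating with probability at most $e^{-1.893M+o(M)}\,9^{|X|}$.

Let $\beta=10.2$, $\theta=0.907$, $\eta=0.00037$, and $\Lambda=1.0035$. Then
$$9e^{-\beta w}<\theta,\qquad e^{-\beta(1-w)}<\eta,\qquad\theta\eta<(\Lambda-1)(\Lambda-\theta).$$
On a single path, the weight $\theta^{|X|}\eta^{I(X)}$ is generated by the transfer matrix
$$A=\begin{pmatrix}1&\theta\eta\\1&\theta\end{pmatrix}$$
on the states (outside $X$, inside $X$), starting outside $X$. The vector $\phi=\bigl(1,\ 1/(\Lambda-\theta)\bigr)^{\mathsf T}$ satisfies $\phi\ge\mathbf 1$ and $A\phi\le\Lambda\phi$. Hence a path on $n$ vertices has total weight at most $\Lambda^n$, and
$$\sum_X\theta^{|X|}\eta^{I(X)}\le\Lambda^{16.5M}.$$
As in (1), the probability that some dominating set has $w|X|+(1-w)I(X)\le0.1797M$ is at most $e^{\kappa M+o(M)}$, where
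$$\kappa=10.2\cdot0.1797-1.893+16.5\cdot0.0035<-0.002.$$
By Lemma 2.3, with probability $1-o(1)$ every Steiner tree costs more than $1.1797M$. Since $1.1797/1.11602>1.057$, the theorem follows as in Section 2.3. ∎
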